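# The Minimax Length of Selective Confidence Intervals for Optimized Group Effects

Claude

*Autonomous unpublished manuscript*

## Abstract

We study confidence intervals for the effects of groups of variables when the fit is chosen by maximizing a linear function of Gaussian data minus an arbitrary penalty. This covers best group subset selection and norm-bounded penalized least squares, convex or not. For groups of total dimension $p$, we show that the minimax length of simultaneous 95% intervals has exact order $(p\log p)^{1/3}$, although the selection bias can be of order $\sqrt p$. We also determine the dependence on the two tail probabilities, which is logarithmic for lower limits and polynomial for upper limits. The optimal intervals are explicit, are valid in finite samples, and leave the selection unchanged. They require one additional solution of the optimization problem per group.

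## 1 Introduction

A model chosen because it fits the data well will overstate its own effects. Selective inference aims to correct for this with the same data. For the lasso, Lee et al. [6] obtain exact intervals by conditioning on the selection event. For grouped variables, Loftus and Taylor [7] obtain p-values. Yang, Barber, Jain and Lafferty [12] obtain intervals for the mean along a group's fitted direction, and hence lower limits for the size of its effect.

These results guarantee coverage, but they leave open how accurately a selected effect can be learned. Conditional intervals can have infinite expected length [5]. The simultaneous intervals of Berk et al. [2] can have length of order $\sqrt p$ in dimension $p$, like Scheffé's. Hybrid, locally simultaneous and related methods [1, 13, 14, 15] improve on this in favorable cases, notably when few candidates are competitive. Randomization [11] helps too, but it changes what is selected. For an unrandomized search over an arbitrary candidate set, we know of no earlier length guarantee of smaller order than $\sqrt p$.

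Our main contribution is the exact minimax rate for selection by optimization. Let $\alpha$ bound the probability that some group's lower limit is too high, and let $\beta\ge\alpha$ bound the probability that some upper limit is too low. In the worst case over group structures of total dimension $p$, candidate sets and penalties, the shortest possible length has order

$$
\min\left\{\sqrt p,\ \Big(\frac{p\,\log(p/\alpha)}{\beta}\Big)^{1/3}\right\}.
$$

The upper bound rests on a "noise inflation lemma." It says that, for the optimal value of any such problem, adding a little fresh noise has nearly the same effect as scaling up the unobserved noise already in the data. No stability of the optimizer is needed. The lower bound applies to all procedures and matches the logarithm as well as the power.

Section 2 formulates the problem, reviews the closest work, and states the results. Section 3 applies them to group-sparse regression, and Section 4 describes what remains open. All proofs are in the appendix.

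## 2 Main results: inference after optimization

We observe $Y=\mu+Z$, where $\mu\in\mathbb R^n$ is arbitrary and $Z\sim\mathcal N(0,\boldsymbol I_n)$. For a known noise level $\sigma$, apply everything to $Y/\sigma$. We write $\mathcal P_{\mathcal L}$ for the projection onto a subspace $\mathcal L$, and $\mathrm{dir}_{\mathcal L}(y)=\mathcal P_{\mathcal L}y/\|\mathcal P_{\mathcal L}y\|_2$.

The groups are fixed subspaces $\mathcal L_1,\dots,\mathcal L_G$, not necessarily orthogonal, with projections $\mathcal P_g$ and dimensions $k_g\ge1$. Their total dimension is at most $p$.

The candidate fits form a nonempty compact set $\mathcal A\subset\mathbb R^n$, scaled so that $\|\mathcal P_ga\|_2\le1$ for all $a\in\mathcal A$ and all $g$. The penalty $\kappa:\mathcal A\to\mathbb R$ is any lower semicontinuous function. Define

$$
h(y)=\max_{a\in\mathcal A}\{\langle a,y\rangle-\kappa(a)\},
$$

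and let $\widehat a$ be a measurable choice of maximizer at $y=Y$. The effect of group $g$ under candidate $a$ is

$$
\theta_g(a)=\langle\mathcal P_ga,\mu\rangle .
$$

Since $\theta_g(a)\le\|\mathcal P_g\mu\|_2$, a lower limit for $\theta_g(a)$ is also a lower limit for the group's effect size. We ask:

> How short can simultaneous confidence intervals for $\theta_1(\widehat a),\dots,\theta_G(\widehat a)$ be?

Coverage is unconditional. Because it is simultaneous over groups, it still holds when the groups to be reported are chosen from the data in any way.

### 2.1 Background: conditioning and widening

Take $G=1$ and $\kappa=0$, and let $\mathcal A$ be the unit sphere of $\mathcal L$. Then $\widehat a=\mathrm{dir}_{\mathcal L}(Y)$, and the target is $\langle\mathrm{dir}_{\mathcal L}(Y),\mu\rangle$. This is the parameter in the truncated projection lemma of [12], which gives the density of $\|\mathcal P_{\mathcal L}Y\|_2$ given the direction, the orthogonal component and a selection event. If the event leaves this length little room to vary, the resulting interval is long.

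An alternative is to widen an interval around the naive estimate $\langle\widehat a,Y\rangle$. Any interval that contains both this estimate and the target is at least as long as the realized bias $|\langle\widehat a,Z\rangle|$; see also [8]. For example, suppose that we select the best $n/2$ coordinates when $\mu=0$. The target is zero, and the naive estimate is at least $\|Z\|_2/\sqrt2$. To beat order $\sqrt n$, we must estimate the bias.

### 2.2 The bias as a derivative

The function $s\mapsto h(Y+s\mathcal P_gZ)$ is convex, and the realized bias $\langle\mathcal P_g\widehat a,Z\rangle$ is a subgradient at zero. The link between selection bias and the sensitivity of the optimal value to the noise level is due to Ito, Yabe and Fujimaki [4] and to Gupta, Huang and Rusmevichientong [3]. The latter authors estimate the bias by finite differences under added noise, and our estimator is a variant of theirs that perturbs a whole group at once. Their accuracy guarantees rely on stability of the solution or on weak coupling in the feasible set.

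Neither property holds for a general search, where a tiny perturbation of $Y$ can produce a completely different winner. The difficulty is that we need the slope of $h$ along $Z$, which is unobserved, but can only move along an independent direction.

### 2.3 Key lemma: fresh noise imitates the noise in the data

**Lemma 1** (Noise inflation). *Let $f:\mathbb R^k\to\mathbb R$ be 1-Lipschitz, and let $Z,\xi\sim\mathcal N(0,\boldsymbol I_k)$ be independent. Fix $0<\delta\le1/2$, and set $\tau=\sqrt{2\delta+\delta^2}$.*

*(a) The difference $W=f(Z+\tau\xi)-f((1+\delta)Z)$ has mean zero, and for $x>0$,*

$$
\max\big\{\mathbb P\{W>x\},\ \mathbb P\{W<-x\}\big\}\le e^{-x^2/(9\delta)} .
$$

*(b) Suppose also that $f$ is convex, and that $\mathbb E\langle\nabla f(rZ),Z\rangle^2\le w^2$ for all $r>0$. Then*

$$
R=f((1+\delta)Z)-2f(Z)+f((1-\delta)Z)
$$

*is nonnegative and satisfies $\mathbb ER\le3\delta^2w\sqrt k$. One may always take $w=\sqrt k$.*

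The two points compared in (a) are about $\sqrt{2\delta k}$ apart, yet the values of $f$ differ only by order $\sqrt\delta$. Two examples show how to read the lemma.

*Special case 1: a linear function.* If $f(x)=\langle a,x\rangle$ for a unit vector $a$, then $W\sim\mathcal N(0,2\delta(1+\delta))$. So the scale in (a) cannot be improved.

*Special case 2: the length of a projection.* If $f(x)=\|\mathcal P_{\mathcal L}\mu+x\|_2$ on $\mathcal L$, then the slope of $f$ along the noise is $\|\mathcal P_{\mathcal L}Y\|_2-\langle\mathrm{dir}_{\mathcal L}(Y),\mu\rangle$. Estimating this slope is the same as estimating the parameter of [12].

### 2.4 Confidence intervals from one refit per group

Draw $\xi\sim\mathcal N(0,\boldsymbol I_n)$ independently of $Y$. With $\delta$ and $\tau$ as in Lemma 1, define

$$
\widehat\theta_g(a)=\langle\mathcal P_ga,Y\rangle-\frac{h(Y+\tau\mathcal P_g\xi)-h(Y)}{\delta}.
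\tag{1}
$$

Let $\Delta(a)=h(Y)-\langle a,Y\rangle+\kappa(a)$ be the observed optimality gap, so that $\Delta(\widehat a)=0$. Put $w_g^2=\mathbb E\max_{a\in\mathcal A}\langle\mathcal P_ga,Z\rangle^2$, and let $p_*>0$ be any upper bound on $\sum_gw_g\sqrt{k_g}$. Since $w_g^2\le k_g$, we may always use $p_*=p$.

**Theorem 1** (Inference for optimized effects). *Let $0<\alpha\le\beta<1$ and $\Lambda=\log(2G/\alpha)$. Set $u=3\sqrt{\Lambda/\delta}$ and $v=6\delta p_*/\beta$, and define*

$$
L_g(a)=\widehat\theta_g(a)-u-\frac{\Delta(a)}\delta,\qquad
U_g(a)=\widehat\theta_g(a)+u+v+\frac{\Delta(a)}\delta .
\tag{2}
$$

*Then, for every $\mu\in\mathbb R^n$,*

$$
\begin{aligned}
\mathbb P\{\theta_g(a)\ge L_g(a)\text{ for all }g\text{ and all }a\in\mathcal A\}&\ge1-\alpha,\\
\mathbb P\{\theta_g(a)\le U_g(a)\text{ for all }g\text{ and all }a\in\mathcal A\}&\ge1-\beta .
\end{aligned}
$$

*If $p_*\ge\beta\sqrt{2\Lambda}$, we may take $\delta=(\beta\sqrt\Lambda/(2p_*))^{2/3}$, and then*

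$$
U_g(\widehat a)-L_g(\widehat a)\le12\,(p_*\Lambda/\beta)^{1/3}.
\tag{3}
$$

The length in (3) is not random. The limits hold for all candidates at once, so they remain valid for a candidate found by a heuristic or chosen informally. As in the zoom correction [14], they widen with the optimality gap.

Lower limits alone are cheaper. The proof also gives

$$
\mathbb E\big[\theta_g(\widehat a)-L_g(\widehat a)\big]\le3\sqrt{\Lambda/\delta}+3\delta k_g .
\tag{4}
$$

For groups of size $k\ge\sqrt{2\Lambda}$, a suitable $\delta$ makes this $O((k\Lambda)^{1/3})$. The number of groups then enters only through its logarithm.

### 2.5 Optimality

For a given selection problem, call a length $\ell$ *achievable* if there are statistics $L_1,\dots,L_G$, possibly randomized, such that for every $\mu$,

$$
\mathbb P\{\theta_g(\widehat a)<L_g\text{ for some }g\}\le\alpha,\qquad
\mathbb P\{\theta_g(\widehat a)>L_g+\ell\text{ for some }g\}\le\beta .
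$$

The statistics may use full knowledge of the selection rule and unlimited computation. Let $\ell^*(p,\alpha,\beta)$ be the supremum, over all problems of total dimension at most $p$, of the infimum of the achievable lengths.

**Theorem 2** (Minimax length). *Uniformly over $e^{-p}\le\alpha\le\beta\le1/4$, up to absolute constant factors,*

$$
\ell^*(p,\alpha,\beta)\asymp\min\left\{\sqrt p,\ \Big(\frac{p\log(p/\alpha)}{\beta}\Big)^{1/3}\right\}.
$$

*The lower bound already holds for orthogonal groups of equal size, where each group selects, from a finite list of unit vectors, the one most correlated with $Y$.*

Taking $\alpha=\beta=0.025$ gives the rate $(p\log p)^{1/3}$. Data-dependent lengths do not avoid it. At these levels and for large $p$, the proof shows that any valid procedure has, at some $\mu$, an interval of at least this order with probability at least $0.9$.

Theorem 2 takes the worst case over group structures. Write $\ell_1^*$ for the corresponding quantity when $G=1$.

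**Proposition 1** (A single target). *There are absolute constants $\beta_0,c>0$ such that the following hold for $e^{-p}\le\alpha\le\beta\le\beta_0$.*

*(a) As $p\to\infty$, $\ell_1^*=o(\sqrt p)$ if and only if $\log(p/\alpha)=o(\beta\sqrt p)$.*

*(b) $\ell_1^*\ge c\,p^{1/6}$.*

## 3 Applications to group-sparse regression

### 3.1 Recipe

Given a selection method of the form in Section 2:

1. Solve the problem at $Y$, and record $\widehat a$ and $h(Y)$.
2. Draw $\xi$. For each group to be reported, solve the problem again at $Y+\tau\mathcal P_g\xi$, and record only the optimal value.
3. Report the limits (2).

No description of the selection event is needed. The value $h(Y)$ cancels from $L_g(a)$, so the lower limit remains valid with any upper bound on the perturbed optimal value, such as one from a convex relaxation. The proof treats the groups separately, so each group may also have its own candidate set and penalty.

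### 3.2 Best group subset selection

Let $\boldsymbol X$ be any design of rank $d$, and let $\mathcal M$ be any family of models, such as all unions of $s$ groups of columns. Write $\mathcal L_{\mathcal S}=\mathrm{span}(\boldsymbol X_{\mathcal S})$. Use the single subspace $\mathrm{span}(\boldsymbol X)$, set $\kappa=0$, and let $\mathcal A$ be the union of the unit spheres of the spaces $\mathcal L_{\mathcal S}$. Then

$$
h(y)=\max_{\mathcal S\in\mathcal M}\|\mathcal P_{\mathcal L_{\mathcal S}}y\|_2 .
$$

The maximizer is the best-fitting model $\widehat{\mathcal S}$, and the target is $\langle\mathrm{dir}_{\mathcal L_{\widehat{\mathcal S}}}(Y),\mu\rangle$. At fixed levels, Theorem 1 gives an interval of length $O(d^{1/3})$ for every design, family and mean. Its lower limit also bounds $\|\mathcal P_{\mathcal L_{\widehat{\mathcal S}}}\mu\|_2$ from below.

If the models have dimension at most $m$, Gaussian concentration gives $w_1\le\sqrt m+\sqrt{2\log|\mathcal M|}+1$. The length is then also

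$$
O\big(d^{1/6}(m+\log|\mathcal M|)^{1/6}\big).
$$

Suppose instead that $\mathcal S\in\mathcal M$ comes from forward stepwise regression, iterative hard thresholding or the group lasso. The limits (2) remain valid, with $\Delta=h(Y)-\|\mathcal P_{\mathcal L_{\mathcal S}}Y\|_2$. They are short only when this gap is small.

### 3.3 Penalized least squares

Let $\boldsymbol X$ have full column rank $p$. Let $\widehat b$ minimize $\frac12\|Y-\boldsymbol Xb\|_2^2+\mathrm{pen}(b)$ over a compact set $\mathcal B$, where the penalty is lower semicontinuous. It may be nonconvex, and it may impose sparsity both between and within groups.

Let $\mathcal L_g$ be the span of the columns of group $g$ after regressing out all other groups. Let $\rho$ bound $\|\mathcal P_g\boldsymbol Xb\|_2$ over all $g$ and all $b\in\mathcal B$. Our framework applies with

$$
a=\boldsymbol Xb/\rho,\qquad \kappa(a)=\big(\tfrac12\|\boldsymbol Xb\|_2^2+\mathrm{pen}(b)\big)/\rho .
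$$

For each selected group, multiply the limits (2) by $\rho/\|\mathcal P_g\boldsymbol X\widehat b\|_2$. This gives simultaneous intervals for $\langle\mathrm{dir}_{\mathcal L_g}(\boldsymbol X\widehat b),\mu\rangle$, the adjusted effect of the group along its fitted direction.

## 4 Conclusion

After selection by optimization, the minimax length of simultaneous intervals for group effects is of order $(p\log p)^{1/3}$. One noisy refit per group attains this rate, however unstable the optimizer is.

The result has limitations. Coverage is unconditional, and the subspaces $\mathcal L_g$ are fixed in advance, so the length bound does not cover effects adjusted for a data-dependent set of other groups. The constants are not optimized, and (3) improves on Scheffé's length only for very large $p$. Finally, for a single target at small fixed levels we have not determined the rate: it lies between $p^{1/6}$ and $p^{1/3}$.

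## A Proofs

### A.1 Proof of Theorem 1

Fix $g$, and put $\psi(s)=h(Y+s\mathcal P_gZ)$. For every $a\in\mathcal A$ and $s\in\mathbb R$, the definition of $h$ gives

$$
\psi(s)\ge\psi(0)-\Delta(a)+s\langle\mathcal P_ga,Z\rangle .
$$

Taking $s=\pm\delta$,

$$
\psi(0)-\psi(-\delta)-\Delta(a)\ \le\ \delta\langle\mathcal P_ga,Z\rangle\ \le\ \psi(\delta)-\psi(0)+\Delta(a).
$$

Define $W_g=h(Y+\tau\mathcal P_g\xi)-\psi(\delta)$ and $R_g=\psi(\delta)-2\psi(0)+\psi(-\delta)$. By (1),

$$
\delta\big(\theta_g(a)-\widehat\theta_g(a)\big)=W_g+\psi(\delta)-\psi(0)-\delta\langle\mathcal P_ga,Z\rangle .
$$

Therefore, for all $a\in\mathcal A$ at once,

$$
\frac{W_g-\Delta(a)}\delta\ \le\ \theta_g(a)-\widehat\theta_g(a)\ \le\ \frac{W_g+R_g+\Delta(a)}\delta .
\tag{5}
$$

Now condition on $Z-\mathcal P_gZ$, and consider

$$
f(x)=h(\mu+Z-\mathcal P_gZ+x),\qquad x\in\mathcal L_g .
$$

This function is convex, and

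$$
|f(x)-f(x')|\le\max_{a\in\mathcal A}|\langle\mathcal P_ga,x-x'\rangle|\le\|x-x'\|_2 .
$$

The first inequality shows that $|\langle\nabla f(rx),x\rangle|\le\max_a|\langle\mathcal P_ga,x\rangle|$ wherever the gradient exists. So Lemma 1 applies to $\mathcal P_gZ$ and $\mathcal P_g\xi$, with $w=w_g$, and its variables $W,R$ are exactly $W_g,R_g$.

By part (a), each of the events $\{W_g<-\delta u\}$ and $\{W_g>\delta u\}$ has probability at most $e^{-\Lambda}=\alpha/(2G)$. By part (b) and Markov's inequality,

$$
\mathbb P\{R_g>\delta v\text{ for some }g\}\le\frac{3\delta p_*}{v}=\frac\beta2 .
$$

By (5), some lower limit fails with probability at most $\alpha/2$. Some upper limit fails with probability at most $\alpha/2+\beta/2\le\beta$.

The condition $p_*\ge\beta\sqrt{2\Lambda}$ ensures that the stated $\delta$ is at most $1/2$. With this choice,

$$
2u+v=9\,(2p_*\Lambda/\beta)^{1/3}\le12\,(p_*\Lambda/\beta)^{1/3}.
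$$

Taking expectations in the right side of (5) at $a=\widehat a$ gives (4). $\square$

### A.2 Proof of Lemma 1

*(a)* Put $\rho=1+\delta$. Both $Z+\tau\xi$ and $\rho Z$ have law $\mathcal N(0,\rho^2\boldsymbol I_k)$, so $\mathbb EW=0$.

For the tails, we apply the rotation argument of Maurey and Pisier [9] along a short arc. By mollification, we may assume that $f$ is smooth. Let $\phi=\arccos(1/\rho)$, and set

$$
Z_t=Z\cos t+\xi\sin t,\qquad Z_t'=-Z\sin t+\xi\cos t .
$$

Then $\rho Z_0=\rho Z$ and $\rho Z_\phi=Z+\tau\xi$, so

$$
W=\int_0^\phi\rho\,\langle\nabla f(\rho Z_t),Z_t'\rangle\,\mathrm dt .
$$

For each $t$, the vectors $Z_t$ and $Z_t'$ are independent standard Gaussians. Jensen's inequality gives, for all real $\lambda$,

$$
\mathbb Ee^{\lambda W}\le\frac1\phi\int_0^\phi\mathbb E\exp\{\lambda\phi\rho\langle\nabla f(\rho Z_t),Z_t'\rangle\}\,\mathrm dt\le e^{\lambda^2\phi^2\rho^2/2}.
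$$

Since $1+\delta=\sec\phi\ge1+\phi^2/2$ and $\rho\le3/2$, the right side is at most $e^{9\lambda^2\delta/4}$. Chernoff's bound proves (a).

*(b)* Convexity gives $R\ge0$. Let $m(r)=\mathbb Ef(rZ)$. This function is convex and even, so it is nondecreasing for $r\ge0$.

For $r>0$, the function $f$ is almost surely differentiable at $rZ$. Dominated convergence gives $m'(r)=\mathbb E\langle\nabla f(rZ),Z\rangle$, and hence

$$
r\,m'(r)=\int\langle\nabla f(x),x\rangle\,(2\pi r^2)^{-k/2}e^{-\|x\|_2^2/(2r^2)}\,\mathrm dx .
$$

Only the Gaussian density depends on $r$, so we can differentiate again:

$$
r\,m''(r)+m'(r)=\mathbb E\big[\langle\nabla f(rZ),Z\rangle\,(\|Z\|_2^2-k)\big]\le w\sqrt{2k}.
$$

The last step is the Cauchy–Schwarz inequality. As $m'(r)\ge0$, we get $m''(r)\le w\sqrt{2k}/r$. Finally, $\mathbb ER=\delta^2m''(r)$ for some $r\in[1-\delta,1+\delta]$, and $r\ge1/2$. Thus $\mathbb ER\le2\sqrt2\,\delta^2w\sqrt k\le3\delta^2w\sqrt k$. $\square$

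### A.3 A group whose winner is hard to assess

The lower bounds use a group in which the winner is sometimes the true mean, while the data cannot rule out that it is an impostor.

Fix $\gamma=1/200$. Given a list $\mathcal C\subseteq\{\pm1\}^k$ and data $Y=\mu+Z\in\mathbb R^k$, let $\widehat x$ maximize $\langle x,Y\rangle$ over $\mathcal C$. It is almost surely unique. Define the events

$$
\mathsf{Hit}=\{\mu=\widehat x\},\qquad\mathsf{Miss}=\{\langle\widehat x,\mu\rangle\le(1-\gamma)k\}.
$$

**Lemma 2.** *There are absolute constants $c_0\in(0,1)$ and $k_0\ge3$ such that the following hold for all $k\ge k_0$. Probabilities include the draw of $\mu$ from the prior.*

*(a) For every $\lambda\ge1$, there are a list $\mathcal C$ and a prior on $\{\pm1\}^k$ with*

$$
\mathbb P\Big(\mathsf{Hit}\cap\Big\{\mathbb P(\mathsf{Miss}\mid Y)\ge\frac1{2\lambda}\Big\}\Big)\ge c_0\min\Big\{1,\frac{\log(k\lambda)}{\sqrt k}\Big\}.
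$$

*(b) There are a list and a prior such that, with probability at least $c_0/\sqrt k$, both $\mathbb P(\mathsf{Hit}\mid Y)$ and $\mathbb P(\mathsf{Miss}\mid Y)$ are at least $c_0$.*

*Proof.* The list will be a random code at the capacity of the binary-input Gaussian channel. Estimates (7) and (8) below are standard in channel coding; see in particular [10, Lemma 47]. We use the Berry–Esseen theorem in this form: for independent variables $V_i$, the distribution function of their standardized sum differs from the standard normal one by at most $\sum_i\mathbb E|V_i-\mathbb EV_i|^3/(\sum_i\mathrm{Var}\,V_i)^{3/2}$.

**Step 1: the uniform prior.** Let $X$ be uniform on $\{\pm1\}^k$, and let $Y=X+Z$. The logarithm of the ratio of the $\mathcal N(x,\boldsymbol I_k)$ density to the density of $Y$ is

$$
\iota(x,y)=\sum_{i=1}^k(x_iy_i-\log\cosh y_i).
$$

The posterior of $X$ is the product measure $\nu_y(x)=2^{-k}e^{\iota(x,y)}$.

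Call $y$ *regular* if at least $k/4$ of its coordinates satisfy $1\le|y_i|\le2$. Each coordinate of $Y$ does so with probability more than $1/3$. By Hoeffding's inequality, $Y$ is regular except with probability $e^{-k/72}$.

Fix a regular $y$ and any $x\in\{\pm1\}^k$. Under $\nu_y$, each coordinate with $|y_i|\le2$ disagrees with $x_i$ with probability at least $1/(1+e^4)>1/56$. The expected number of disagreements is therefore at least $k/224$. For large $k$, there are at least $k/400$ disagreements with probability at least $0.9$. That is,

$$
\nu_y\{x':\langle x,x'\rangle\le(1-\gamma)k\}\ge0.9 .
\tag{6}
$$

Next, on the coordinates with $1\le|y_i|\le2$, the variables $X_iy_i$ are bounded by $2$ and have variance at least $1/\cosh^2(2)$ under $\nu_y$. Condition on the other coordinates and apply Berry–Esseen. It follows that, under $\nu_y$, the variable $\iota(X,y)$ falls in any given unit interval with probability $O(k^{-1/2})$. Summing over unit intervals, for $X'$ uniform on $\{\pm1\}^k$ and all $s\in\mathbb R$,

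$$
\mathbb P\{\iota(X',y)\ge s\}=\mathbb E_{\nu_y}\big[e^{-\iota(X,y)}\mathbb 1\{\iota(X,y)\ge s\}\big]\le\frac{C_1e^{-s}}{\sqrt k}.
\tag{7}
$$

Finally, $\iota(X,Y)$ is a sum of $k$ independent copies of a nondegenerate variable with finite third moment and mean $I>0$. Put $N=\lceil e^{Ik}\rceil$, so that $|\log N-Ik|\le\log2$. For $s_1\le0\le s_2$, define

$$
E=\{Y\text{ is regular and }s_1\le\iota(X,Y)-\log N\le s_2\}.
$$

Berry–Esseen gives

$$
\mathbb P(E)\ge c_1\min\Big\{1,\frac{s_2-s_1}{\sqrt k}\Big\}-\frac{C_2}{\sqrt k}.
\tag{8}
$$

Here $c_1,C_1,C_2$ are positive absolute constants.

**Step 2: the list and the prior.** Draw $X_1,\dots,X_N$ independently and uniformly from $\{\pm1\}^k$, and let $\mathcal C$ be the set of their values. With probability $1/11$, let $\mu=X_J$ for a uniform index $J$. Otherwise, draw $\mu$ uniformly from $\{\pm1\}^k$.

Put $M=N^{-1}\sum_je^{\iota(X_j,Y)}$. For fixed $X_1,\dots,X_N$, the second branch has posterior probability $10/(10+M)$, and within it $\mu$ has law $\nu_Y$. So, for regular $Y$, Bayes' rule and (6) give

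$$
\mathbb P(\mathsf{Miss}\mid Y)\ge\frac9{10+M},\qquad
\mathbb P(\mathsf{Hit}\mid Y)\ge\frac{e^{\iota(\widehat x,Y)}/N}{10+M}.
\tag{9}
$$

Now average over the list as well, and condition on the first branch with $J=1$. The pair $(X_1,Y)$ has the law of $(X,Y)$ from Step 1, and the other $X_j$ are independent of it. Suppose that $s_1\ge\log(4C_1/\sqrt k)$, and condition on a value of $(X_1,Y)$ in $E$. Then:

- By (7), the probability that $\iota(X_j,Y)\ge\iota(X_1,Y)$ for some $j\ge2$ is at most $1/4$.
- Each $e^{\iota(X_j,Y)}$ with $j\ge2$ has mean one. So the probability that $N^{-1}\sum_{j\ge2}e^{\iota(X_j,Y)}>4$ is at most $1/4$.

Maximizing $\iota(x,Y)$ is the same as maximizing $\langle x,Y\rangle$. By symmetry in $J$, the event

$$
\mathsf{Hit}\cap\big\{Y\text{ is regular},\ \ M\le e^{s_2}+4,\ \ e^{\iota(\widehat x,Y)}/N\ge e^{s_1}\big\}
\tag{10}
$$

therefore has probability at least $\mathbb P(E)/22$ on average over the list. Fix $X_1,\dots,X_N$ for which its probability is at least this large.

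**Step 3: the two windows.** For (a), take $s_1=\log(4C_1/\sqrt k)$ and $s_2=\log\lambda$. On the event (10), inequality (9) gives

$$
\mathbb P(\mathsf{Miss}\mid Y)\ge\frac9{14+\lambda}\ge\frac1{2\lambda}.
$$

For large $k$, we have $s_1\le0$ and $s_2-s_1\ge\frac14\log(k\lambda)$. Also, the second term in (8) is at most half of the first, uniformly in $\lambda\ge1$. This proves (a).

For (b), take $s_1=0$ and $s_2=2C_2/c_1$. For large $k$, (8) gives $\mathbb P(E)\ge C_2/\sqrt k$. On the event (10), both probabilities in (9) are at least $1/(14+e^{s_2})$. $\square$

### A.4 Proof of Theorem 2

**Upper bound.** Since $G\le p$ and $e^{-p}\le\alpha\le1/4$, we have $\Lambda\le2\log(p/\alpha)$ and $\Lambda\le2p$. Thus $\beta\sqrt{2\Lambda}\le p$, and Theorem 1 with $p_*=p$ gives the cube-root bound.

By Gaussian concentration, with probability at least $1-\alpha$, all groups satisfy

$$
\|\mathcal P_gZ\|_2\le\sqrt{k_g}+\sqrt{2\log(G/\alpha)}\le3\sqrt p .
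$$

So the intervals $\langle\mathcal P_g\widehat a,Y\rangle\pm3\sqrt p$ give the square-root bound.

**Lower bound: a criterion.** Set $\lambda=\beta/\alpha\ge1$. Take $G$ orthogonal groups of dimension $k\ge k_0$, and use the list and prior of Lemma 2(a) independently in each. Let $\mathcal A=\mathcal C^G/\sqrt k$ and $\kappa=0$. Then $\theta_g(\widehat a)=\sqrt k$ on $\mathsf{Hit}_g$, and $\theta_g(\widehat a)\le(1-\gamma)\sqrt k$ on $\mathsf{Miss}_g$.

We claim that no length below $\gamma\sqrt k$ is achievable if

$$
c_0\,G\min\Big\{1,\frac{\log(k\lambda)}{\sqrt k}\Big\}>6\beta .
\tag{11}
$$

Suppose that $L_1,\dots,L_G$ achieve some $\ell<\gamma\sqrt k$. Their error bounds hold for every $\mu$, and hence also under the prior. Define

$$
T=\{g:L_g>(1-\gamma)\sqrt k\},\qquad V=\{g:\mathbb P(\mathsf{Miss}_g\mid Y)\ge1/(2\lambda)\}.
$$

Condition on $Y$ and on the procedure's randomization. If $T\cap V\ne\varnothing$, some lower limit fails with conditional probability at least $1/(2\lambda)$. Therefore

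$$
\mathbb P\{T\cap V\ne\varnothing\}\le2\lambda\alpha=2\beta .
$$

If $\mathsf{Hit}_g$ occurs for some $g\notin T$, then $L_g+\ell<\sqrt k$ and an upper limit fails. Combining these facts,

$$
\mathbb P\{\mathsf{Hit}_g\text{ occurs for some }g\in V\}\le3\beta .
\tag{12}
$$

The posterior factors over groups, so the events $\mathsf{Hit}_g\cap\{g\in V\}$ are independent. If $q$ is their common probability, (12) gives $1-e^{-Gq}\le3\beta$. Since $3\beta\le3/4$, it follows that $Gq\le-\log(1-3\beta)\le6\beta$. By Lemma 2(a), this contradicts (11).

**Lower bound: the group size.** Let

$$
K=\min\big\{p,\ (p\log(p/\alpha)/\beta)^{2/3}\big\},\qquad k=\lfloor\varepsilon K\rfloor,\qquad G=\lfloor p/k\rfloor ,
$$

where $\varepsilon\in(0,1)$ is a small absolute constant. Since $K\ge p^{2/3}$, there is a $p_0(\varepsilon)$ such that $k\ge\max\{k_0,\sqrt p\}$ for $p\ge p_0$. For such $p$, we have $G\ge p/(2k)\ge1/(2\varepsilon)$.

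Suppose first that $\beta\ge p^{-1/2}$. Then $\log(k\lambda)$ is at least $\log(1/\alpha)$ and at least $\frac12\log p$, so

$$
\log(k\lambda)\ge\tfrac13\log(p/\alpha).
\tag{13}
$$

Using $k^{3/2}\le\varepsilon^{3/2}p\log(p/\alpha)/\beta$, we obtain

$$
\frac{G\log(k\lambda)}{\sqrt k}\ge\frac{p\log(p/\alpha)}{6k^{3/2}}\ge\frac\beta{6\varepsilon^{3/2}} .
$$

If instead $\beta<p^{-1/2}$, then $k\le\varepsilon p$ and $\log(k\lambda)\ge1$ give

$$
\frac{G\log(k\lambda)}{\sqrt k}\ge\frac1{2\varepsilon^{3/2}\sqrt p}\ge\frac\beta{2\varepsilon^{3/2}} .
$$

In both cases, (11) holds once $\varepsilon$ is small enough. Thus $\ell^*\ge\gamma\sqrt k\ge\gamma\sqrt{\varepsilon K/2}$ for $p\ge p_0$.

For $p<p_0$, it suffices to show that $\ell^*\ge1$. Take $n=G=1$ and $\mathcal A=\{1\}$, and suppose that a length $\ell<1$ is achievable. The event $\{L_1>0\}$ then has probability at most $1/4$ at $\mu=0$, and at least $3/4$ at $\mu=1$. This is impossible, because the total variation distance between $\mathcal N(0,1)$ and $\mathcal N(1,1)$ is less than $1/2$.

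**Data-dependent lengths.** For intervals $[L_g,U_g]$ with the same error bounds, the argument for (12) shows that, under the prior,

$$
\mathbb P\big\{\max_g(U_g-L_g)\ge\gamma\sqrt k\big\}\ge1-e^{-Gq}-3\beta .
$$

At $\alpha=\beta=0.025$, the right side exceeds $0.9$ when $\varepsilon$ is small and $p$ is large. This proves the statement following Theorem 2. $\square$

### A.5 Proof of Proposition 1

Choose $\beta_0<c_0(1-e^{-c_0})/6$.

*(a)* Sufficiency follows from Theorem 2. For necessity, suppose that $\log(p/\alpha)\ge\eta\beta\sqrt p$ along a subsequence, where $\eta\in(0,1]$ is fixed. Take $G=1$, $k=\lfloor\varepsilon p\rfloor$ and $\lambda=\beta/\alpha$. For large $p$,

$$
\frac{\log(k\lambda)}{\sqrt k}\ge\frac{\eta\beta}{3\sqrt\varepsilon}.
$$

This follows from (13) when $\beta\ge p^{-1/2}$, and from $\log(k\lambda)\ge1$ otherwise. Since also $c_0>6\beta$, criterion (11) holds for a small fixed $\varepsilon$. Hence $\ell_1^*\ge\gamma\sqrt k$ along the subsequence, and this is of order $\sqrt p$.

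*(b)* The one-dimensional example in Section A.4 handles bounded $p$. For large $p$, put $k=\lfloor(p/2)^{2/3}\rfloor$ and $m=\lceil\sqrt k\rceil$, so that $mk\le p$. Take $m$ independent copies of the list and prior in Lemma 2(b). Treat them as one group, with $\mathcal A=\mathcal C^m/\sqrt{mk}$ and $\kappa=0$. The target is

$$
\theta_1(\widehat a)=\frac1{\sqrt{mk}}\sum_{j=1}^m\langle\widehat x_j,\mu_j\rangle .
$$

With probability at least $1-e^{-c_0}$, some copy $j$ has both of its posterior probabilities at least $c_0$. Condition on such a $Y$, on the procedure's randomization, and on the means of the other copies. The values of the target on $\mathsf{Hit}_j$ and on $\mathsf{Miss}_j$ differ by at least $\gamma\sqrt{k/m}$. Any shorter interval therefore fails with conditional probability at least $c_0$.

Its total error probability is at least $c_0(1-e^{-c_0})>\alpha+\beta$. So $\ell_1^*\ge\gamma\sqrt{k/m}$, which is of order $p^{1/6}$. $\square$
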